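\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\W}{\mathsf W}
\newcommand{\Sv}{\mathsf S}
\newcommand{\Hv}{\mathsf H}
\newcommand{\Rv}{\mathsf R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Frac}{Frac}

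\begin{document}

\title{Galoisian Criteria for Irreducibility in Any Order, and the Malgrange Pseudogroups of the Painlev\'e Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the rational vector fields with a large Malgrange pseudogroup by the Galois groups of their variational equations. This extends a criterion of Casale and Weil to every dimension, to fields without invariant forms, and to transcendental or divergent solutions. In dimension three we add a test which works when the first variational equation is solvable. As an application, we show that the Painlev\'e equations I to V have a maximal Malgrange pseudogroup for \emph{every} value of their parameters, apart from the classical cases solved by quadratures. We also prove the irreducibility of all members of the second Painlev\'e hierarchy with parameter zero. The general theorems are proved in the Appendix.
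\end{abstract}

\tableofcontents

\medskip
\noindent\textbf{Keywords:} Differential Galois Theory, Malgrange Pseudogroup, Variational Equations, Painlev\'e Equations.

\noindent\textbf{MSC Classification:} 34M55, 34M15, 12H05, 58H05, 17B66.

\section*{Introduction}

Painlev\'e expected the irreducibility of his equations to follow from a nonlinear Galois theory. Irreducibility was first established by other means, beginning with Nishioka \cite{Ni} and Umemura \cite{U1}. The Galois theory came later \cite{U2,Ma}. It attaches to a rational vector field $X$ the pseudogroup $Mal(X)$ of symmetries of its rational differential invariants. Casale \cite{C2} proved that an equation of order two is irreducible when this pseudogroup is as large as the time form and the area form allow. This property says more than irreducibility, since it excludes every further rational geometric structure on the space of solutions.

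Casale and Weil \cite{CW} gave the following test for it. Let $X$ be a vector field on a $3$-fold, with a closed $1$-form $\alpha$ and a nonzero closed $2$-form $\gamma$ such that $\alpha(X)=1$ and $\iota_X\gamma=0$. Suppose that, along an algebraic solution, the first variational equation has a Galois group which is not virtually solvable, and some higher one has a group of dimension greater than $5$. Then
\begin{equation}\label{max}
Mal(X)=\{\varphi\mid \varphi^*\alpha=\alpha,\ \varphi^*\gamma=\gamma\}.
\end{equation}
When \eqref{max} holds we say that $Mal(X)$ is \emph{maximal}.

Maximality is known for $P_I$ \cite{C1}, and for $P_{VI}$ away from the Picard parameters, where it fails \cite{CL}. The test of \cite{CW} gives it for $P_{II}$ with parameter $0$ and for a family of equations $P_{III}$. Casale and Davy \cite{CD} then obtained it for each Painlev\'e family outside an unspecified countable union of proper subvarieties of the parameter space. To our knowledge the remaining parameters of $P_{II},\dots,P_V$ were open. Most of these equations have no algebraic solution on which to run the test.

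In this paper, $M$ is a smooth irreducible complex variety of dimension $N+1$, with $N\ge2$, and $X\neq0$ is a rational vector field on $M$. A \emph{solution} may take its values in any differential field $K$ with constants $\CC$, for instance a field of formal series. The Galois group over $K$ of its $k$-th normal variational equation is written $G_k$. It is a group of $k$-jets of diffeomorphisms of $(\CC^N,0)$. Precise definitions are in Section~1. Our first theorem uses no invariant form.

\begin{theorem}\label{T1}
The following are equivalent.
\begin{itemize}
\item[(a)] For some solution, $G_1\supset SL_N$, and the Lie algebra of some $G_k$ contains a field whose initial form has degree at least $2$ and is not collinear to the Euler field.
\item[(b)] $X$ has no nonconstant rational first integral, and the generic solution satisfies (a) with $k=2$.
\item[(c)] $X$ has no nonconstant rational first integral, and in suitable coordinates the transversal Lie algebra of $Mal(X)$ consists of all formal vector fields, or of those with constant divergence, or of those with zero divergence.
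\end{itemize}
\end{theorem}

In the presence of invariant forms, a dimension count is enough.

\begin{theorem}\label{T2}
Let $\alpha,\gamma$ be closed rational forms with $\alpha(X)=1$ and $\iota_X\gamma=0$, where $\alpha$ has degree one. Assume that either $\gamma$ is a nonzero $N$-form and $\Sigma=SL_N$, or $N\geq4$, $\gamma$ is a $2$-form of rank $N$ and $\Sigma=Sp_N$. In the second case, consider only solutions at which $\gamma$ is regular of rank $N$.

Then $Mal(X)$ is maximal if and only if some solution satisfies $G_1\supset\Sigma$ and $\dim G_k>\dim\Sigma$ for some $k$. If so, the generic solution does, with $k=2$.
\end{theorem}

The theorem of \cite{CW} follows from the case of an algebraic solution with $N=2$ (Remark~\ref{RCW}). The next result does without the hypothesis on $G_1$. For $N=2$, call a solution \emph{twisted} if, in suitable linear coordinates, the Lie algebra of $G_3$ contains fields with initial forms
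$$u_1\partial_1-u_2\partial_2\qquad\text{and}\qquad u_1u_2\,(u_1\partial_1-u_2\partial_2).$$

\begin{theorem}\label{T3}
Let $N=2$, let $\alpha,\gamma$ be as in Theorem~\ref{T2}, and let $y$ be a twisted solution at which $\gamma$ is regular and nonzero. If $Mal(X)$ is not maximal, then $y$ is algebraic and all its variational equations have virtually abelian Galois groups over $\CC(y)$.
\end{theorem}

These conditions imply irreducibility in every order.

\begin{theorem}\label{T4}
Assume that $Xx=1$ for some $x\in\CC(M)$. If $X$ satisfies the conditions of Theorem~\ref{T1} or of Theorem~\ref{T2}, then the differential system defined by $X$ is minimal and irreducible over $\CC(x)$.
\end{theorem}

Our main application is the following. We write $A,B,C,D$ for the Painlev\'e parameters usually denoted $\alpha,\beta,\gamma,\delta$.

\begin{theorem}\label{T5}
The Malgrange pseudogroup of each of $P_I,\dots,P_V$ is maximal for all complex values of the parameters, with the exception of $P_{III}$ with $A=C=0$ or $B=D=0$, and of $P_V$ with $C=D=0$.
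\end{theorem}

The excepted equations are the classical degenerate ones, which have a rational first integral. Together with \cite{CL}, Theorem~\ref{T5} thus decides maximality for all Painlev\'e equations. Its proof takes two steps for each equation. We find a twisted formal solution at infinity by computing one Birkhoff coefficient. We then exclude the exception in Theorem~\ref{T3} by looking at ramification, residues or a logarithm.

Several ideas are borrowed. The comparison of variational groups with $Mal(X)$ along a curve is due to Casale \cite{C3}, following \cite{Zi,MRS}. Recognizing maximality from the growth of jets goes back to \cite{C2,CD}. Differentiating with respect to the field of definition of a solution is the principle of \cite{U2}. Normal forms of the Painlev\'e equations at infinity were studied by Takano, Yoshida and Bittmann (see \cite{Bi}). Their nonlinear exponential torus is central to the wild dynamics of Klime\v s \cite{Kl} and Paul--Ramis \cite{PR}. The use of jets of an invariant subvariety in Theorem~\ref{T4} is inspired by \cite{PZ}.

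Section 1 gives the definitions and shows that the restrictions in Theorems~\ref{T1}--\ref{T3} are needed. Sections 2 to 4 prove Theorem~\ref{T5}, and Section 5 treats the second Painlev\'e hierarchy. Appendix A reviews coframe bundles, Appendix B attaches a Lie algebra to a solution, and Appendix C proves Theorems~\ref{T1}--\ref{T4}.

\section{Definitions}

\subsection{Irreducibility}

Assume that $Xx=1$, so that $X$ is a differential system of order $N$ over $\CC(x)$. In this subsection, differential extensions of $\CC(x)$ may have new constants. A solution $y$ of the system is \emph{generic over} such an extension $L$ if $\trdeg L(y)/L=N$.

\begin{definition}
The system is \emph{minimal} if $\trdeg L(y)/L\in\{0,N\}$ for every differential field $L\supset\CC(x)$ and every solution $y$ generic over $\CC(x)$.

It is \emph{reducible} if some solution generic over $\CC(x)$ lies in the last field of a tower $\CC(x)=K_0\subset\dots\subset K_m$ of differential fields, where each step is of one of these kinds:
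\begin{itemize}
\item it has transcendence degree less than $N$;
\item it is generated by the entries of a matrix $f$ with $\delta f=\Omega f$, where $\Omega$ has entries in $K_i$;
\item it is generated by a point $f$ of a complex abelian variety whose logarithmic derivative is defined over $K_i$.
\end{itemize}
\end{definition}

For $N=2$ this allows all the towers of \cite[Section 1.1]{CW}.

\subsection{Variational Equations}

Let $M^\circ$ be the open set where $X$ is regular and nonzero, and let $(K,\delta)$ be a differential field with constants $\CC$. A \emph{solution} is a point $y\in M^\circ(K)$ with $\delta(f(y))=(Xf)(y)$ for all $f$ regular at $y$. It is \emph{algebraic} if $\trdeg\CC(y)/\CC=1$. If $X$ has no nonconstant rational first integral, the generic point of $M$ is a solution in $(\CC(M),X)$. We call it the \emph{generic solution}.

On the completed local ring of $M_K$ at $y$, let $X$ act $K$-linearly, and let $\delta'$ be the continuous extension of $\delta$ which kills the functions of $M$. These derivations commute, and $\delta'+X$ preserves the maximal ideal. The kernel of $X$ is the ring of formal first integrals. Restriction identifies it with the ring of any transversal, a power series ring in $N$ variables. Its maximal ideal $\fm$ is stable under $\delta'$.

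The \emph{normal variational equation of order $k$} is the differential module $\fm/\fm^{k+1}$. This is the covariational form of \cite[Appendix B]{CW}. Let $E_k$ be its Picard--Vessiot field \cite{PS}, and $E=\bigcup E_k$. There are independent formal first integrals $u=(u_1,\dots,u_N)$, with coefficients in $E$ and vanishing at $y$, such that $\delta'u=0$. The field $E_k$ is generated by the coefficients of the $k$-jet of $u$. Equivalently, it is generated by the expansion to order $k$ of the nearby solutions in powers of $u$.

\subsection{The Galois Groups and the Malgrange Pseudogroup}

Let $\Gamma_k$ be the group of $k$-jets of diffeomorphisms of $(\CC^N,0)$. A Galois automorphism $\sigma$ acts by $\sigma(u)=\varphi_\sigma(u)$, where $\varphi_\sigma$ has constant coefficients. This embeds $G_k=\mathrm{Gal}(E_k/K)$ in $\Gamma_k$, and $G_{k+1}\to G_k$ is onto. Put $\fg=\varprojlim \mathrm{Lie}(G_k)$. The same $u$ can be used over the smaller field $\CC(y)$, and the groups over $\CC(y)$ contain those over $K$.

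Let $\W$ be the Lie algebra of formal vector fields in $u$, and $\W^{(m)}$ the fields with homogeneous coefficients of degree $m$. The \emph{initial form} $\ini(v)$ is the lowest nonzero homogeneous part of $v$. For a subalgebra $\fa\subset\W$, the initial forms span a graded Lie algebra $\gr\fa$.

We write $\Sv$ for the divergence-free fields and $\Hv$ for the Hamiltonian fields. We write $\Rv$ for the \emph{radial} fields $f\mathcal E$, where $\mathcal E=\sum u_i\partial_i$ is the Euler field. For $m\ge1$ we have $\W^{(m)}=\Sv^{(m)}\oplus\Rv^{(m)}$, a sum of two non-isomorphic irreducible $\mathfrak{sl}_N$-modules. The $\mathfrak{sp}_N$-module $\Hv^{(m)}$ is irreducible.

As in \cite[Appendix C.2]{CW}, $Mal(X)$ is the groupoid of formal maps which preserve the rational first integrals of the prolongations of $X$ to the frame bundles $R_kM$. Equalities such as \eqref{max} are meant over a dense open set. The transversal Lie algebra of $Mal(X)$ consists of the formal fields on the space of leaves, at the generic point, which preserve all rational differential invariants of the foliation (see B.1).

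\begin{remark}\label{RCW}
The hypotheses of \cite{CW} concern the full variational equations. Their formal Galois group acts on coordinates $(\tau,u)$ with $X=\partial/\partial\tau$. An element acting trivially on $u$ has the form $(\tau,u)\mapsto(\tau+g(u),u)$ with $g(0)=0$. It preserves $\alpha$, so $g=0$. Hence the full and normal formal groups coincide. At order one the two groups differ by a unipotent kernel, and an algebraic subgroup of $GL_2$ which is not virtually solvable contains $SL_2$. So Theorem~\ref{T2} contains the theorem of \cite{CW}.
\end{remark}

\begin{remark}\label{Rinv}
The normal variational equations depend only on the foliation, up to rescaling $\delta$. A finite extension of $K$ does not change $\fg$. By the last sentence of Theorem~\ref{T2}, maximality is therefore invariant under birational maps, finite coverings and changes of the independent variable.
\end{remark}

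\begin{example}
The bound in Theorem~\ref{T2} is optimal: the zero solution of a linear system with Galois group $\Sigma$ has $G_k=\Sigma$ for all $k$. The exception in Theorem~\ref{T3} occurs: the Hamiltonian $qp+(qp)^2/x$ has the first integral $qp$, and its zero solution is twisted by Lemma~\ref{Ltwist} below.
\end{example}

\begin{example}
Without $\gamma$, no condition on the dimension can replace the non-radiality in Theorem~\ref{T1}. Consider
$$y'=z+fy,\qquad z'=xy+fz,\qquad f=\frac yx+\frac{y^2}{x-1}.$$
Along $y=z=0$, the first variational equation is Airy's, so $G_1=SL_2$. The monodromies around $0$ and $1$ are tangent to the identity, with initial terms $2i\pi y\,\mathcal E$ and $2i\pi y^2\mathcal E$. Thus $\gr\fg$ contains $\Rv^{(2)}$ and $\Rv^{(3)}$. Since $[g\mathcal E,h\mathcal E]=(\deg h-\deg g)gh\,\mathcal E$, the dimension of $G_k$ is unbounded. Yet the system is reducible, because $w=z/y$ satisfies $w'=x-w^2$.

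The pencil of lines through the origin is an $SL_2$-invariant singular foliation. The web argument in Appendix C.3 of the arXiv version of \cite{CW} overlooks it, and we do not use that argument.
\end{example}

\section{Twisted Solutions and the Painlev\'e I and II Equations}

A system $q'=\partial H/\partial p$, $p'=-\partial H/\partial q$ has the invariant forms $\alpha=dx$ and $\gamma=dp\wedge dq-dH\wedge dx$. We use the Painlev\'e property in the following form \cite{GLS}. Solutions of $P_I,P_{II},P_{IV}$ are meromorphic on $\CC$, and those of $P_{III},P_V$ are meromorphic on the universal covering of $\CC^*$. So an algebraic solution of $P_I,P_{II}$ or $P_{IV}$ is rational. The same holds for $P_{III}$ and $P_V$ if the solution has an unramified branch at infinity.

\subsection{A Test for Twisted Solutions}

Put $\theta=x\,d/dx$. Let $\cO=\CC[[x^{-1/r}]]$, with $r$ sufficiently divisible. Let $\fn$ be its maximal ideal and $K$ its fraction field. In each case below, a substitution $q=q_0(x)+x^s\xi$, $p=x^{s'}\eta$ with $\kappa=s+s'>0$ gives a system
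\begin{equation}\label{bout}
\theta\xi+s\xi=z\,\partial_\eta\cH,\qquad \theta\eta+s'\eta=-z\,\partial_\xi\cH,\qquad z=x^\kappa,\quad \cH\in\cO[[\xi,\eta]].
\end{equation}
Assume that the reduction $h\in\CC[[\xi,\eta]]$ of $\cH$ modulo $\fn$ has a nondegenerate critical point at $0$. After a change in $SL_2(\CC)$, and up to a constant, $h=\lambda\xi\eta+\sum_{i+j\ge3}h_{ij}\xi^i\eta^j$. Its Birkhoff normal form is $\lambda\xi\eta+c(h)(\xi\eta)^2+\cdots$, where
\begin{equation}\label{birk}
c(h)=h_{22}-\frac3\lambda\,(h_{30}h_{03}+h_{21}h_{12}).
\end{equation}
For $h=\eta^2/2-U(\xi)$ this gives $c(h)=\Delta/(48\,U''(0)^2)$, with $\Delta=(5U'''^2-3U''U'''')(0)$.

\begin{lemma}\label{Ltwist}
The system \eqref{bout} has a unique solution with $\xi,\eta\in\fn$. If $c(h)\ne0$, this solution is twisted.
\end{lemma}

\begin{proof}
Divide the equations by $z$. The Hessian of $h$ is invertible, and $z^{-1}$ and $z^{-1}\theta$ raise the $\fn$-adic valuation. Successive approximations give existence and uniqueness.

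Translate this solution to the origin, and subtract $(s-s')\xi\eta/2z$ from $\cH$. We may then assume that $s=s'=\kappa/2$ and that $\cH$ has order two in $(\xi,\eta)$, without changing $h$. The variables $Q=\sqrt z\,\xi$, $P=\sqrt z\,\eta$ are canonical, with Hamiltonian $z^2\cH$ for the derivation $\theta$.

Let $g\in\cO[\xi,\eta]$ be homogeneous of degree $d\ge2$, with coefficients in $\fn$ if $d=2$. The time-one flow $\Phi$ of the Hamiltonian $zg$ replaces $\cH$ by $\cH\circ\Phi+z^{-1}\mathcal R$, where $\mathcal R\in\cO[[\xi,\eta]]$ has order at least $d$. Now $\{\xi\eta,\xi^i\eta^j\}=(j-i)\xi^i\eta^j$ and $\lambda\neq0$. So, for $d=2,3,4$ in turn, an $\fn$-adically convergent sequence of such changes removes the monomials of degree $d$ with $i\neq j$. Modulo $\fn$ this is the Birkhoff normalization of $h$. We obtain
$$z^2\cH=z\tilde\lambda\,QP+\tilde c\,(QP)^2+O(5),\qquad \tilde\lambda\in\lambda+\fn,\quad \tilde c\in c(h)+\fn .$$

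Put $\Lambda=\int z\tilde\lambda\,dx/x$ and $\ell=\int\tilde c\,dx/x\in c(h)\log x+\cO$. Up to terms of order four,
$$u_1=Qe^{-\Lambda}(1-2\ell\, QP),\qquad u_2=Pe^{\Lambda}(1+2\ell\, QP)$$
are first integrals. Hence $E_3=K(e^\Lambda,\log x)$. The element $e^\Lambda$ is transcendental over $K$ because $\theta\Lambda\notin\cO$, and $\log x$ is transcendental too. By the Kolchin--Ostrowski theorem they are algebraically independent. The derivations $e^\Lambda\partial/\partial e^\Lambda$ and $\partial/\partial\log x$ therefore belong to $\mathrm{Lie}(G_3)$. They act on $u$ by nonzero multiples of the two required fields.
\end{proof}

\subsection{The Equations $P_I$ and $P_{II}$}

For $P_I:\ q''=6q^2+x$, with $p=q'$, put $q=x^{1/2}(\xi_0+\xi)$ and $p=x^{3/4}\eta$, where $\xi_0^2=-1/6$. Then $h=\eta^2/2-U$ with $U=2(\xi_0+\xi)^3+\xi_0+\xi$, and $\Delta=720$.

For $P_{II}:\ q''=2q^3+xq+A$, put $q=x^{1/2}(\xi_0+\xi)$ and $p=x\eta$, where $\xi_0^2=-1/2$. For every $A$ we get $U=\frac12(\xi_0+\xi)^4+\frac12(\xi_0+\xi)^2$, and $\Delta=-288$.

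In both cases Lemma~\ref{Ltwist} gives a twisted solution $q\sim\xi_0x^{1/2}$. It is not rational, so it is not algebraic. By Theorem~\ref{T3}, the pseudogroup is maximal.

\section{The Painlev\'e III Equations}

With $q=\log y$, which we use as a formal coordinate, and $p=\theta q$, the equation $P_{III}$ reads
$$\theta^2q=x\,(Ay+By^{-1})+x^2(Cy^2+Dy^{-2}).$$
Outside the excepted cases, scalings of $x,y$ and the map $y\mapsto1/y$ reduce it to one of three types. In each of them, $h=\eta^2/2-U$ is given by the following table.
$$
\begin{array}{c|c|c|c|c|c}
\text{type}&(A,B,C,D)&y&p&U&\Delta\\ \hline
D_6&(A,B,1,-1)&e^\xi&x\eta&\cosh2\xi&-192\\
D_7&(1,B,0,-1)&x^{1/3}e^\xi&x^{2/3}\eta&e^\xi+\frac12e^{-2\xi}&-36\\
D_8&(1,-1,0,0)&e^\xi&x^{1/2}\eta&2\cosh\xi&-12
\end{array}
$$
So there is always a twisted solution $y$. If it is not algebraic, Theorem~\ref{T3} applies. Assume now that it is algebraic.

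\emph{Type $D_6$.} The solution is $y=1-\frac{A+B}{4x}+\cdots\in\CC[[1/x]]$, so it is rational. By the equation, the poles of $y$ and of $1/y$ in $\CC^*$ are simple with residue $\pm1$. One of these two functions is regular at $0$, and the residue theorem applied to it gives $A+B\in4\ZZ$. There is a birational B\"acklund transformation $(A,B)\mapsto(A+2,B+2)$ \cite[\S32.7(iii)]{DLMF}. By Remark~\ref{Rinv} we may assume $A+B=0$, and then the twisted solution is $y=1$.

\emph{Type $D_7$.} This equation has an algebraic solution only if $B\in2\ZZ$, and there is a birational B\"acklund transformation $B\mapsto B+2$ (see \cite{OKSO} and \cite[\S\S32.7(iii), 32.9(i)]{DLMF}). We may assume $B=0$, and then the twisted solution is $y=x^{1/3}$.

\emph{Type $D_8$.} The twisted solution is $y=1$.

The first variational equations along these three solutions are
$$\theta^2w=(2Ax+4x^2)\,w,\qquad \theta^2w=3x^{4/3}w,\qquad \theta^2w=2xw.$$
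(Such equations are studied systematically in \cite{APT}.) Each has the double exponent $0$ at $x=0$, hence a logarithmic solution. So the Galois group over $\CC(y)$ contains a nontrivial unipotent element. It also contains a one-dimensional torus, since $y$ is twisted. A subgroup of $SL_2$ with both properties is not virtually abelian. By Theorem~\ref{T3}, the pseudogroup is maximal.

\section{The Painlev\'e IV and V Equations}

We use the standard Hamiltonians, which depend on parameters $a_i$. In both families, every translation of these parameters by integers is realized by a birational B\"acklund transformation; see \cite{KNY}.

\subsection{The Equation $P_{IV}$}

Let $H=qp(p-q-2x)-2a_1p-2a_2q$, so that
$$q'=q(2p-q-2x)-2a_1,\qquad p'=p(2q-p+2x)+2a_2 .$$
Eliminating $p$ gives $P_{IV}$ with $A=1-a_1-2a_2$ and $B=-2a_1^2$. The substitution $q=x\xi$, $p=x\eta$ gives $h=\xi\eta(\eta-\xi-2)$, and $c(h)=-3/2$ by \eqref{birk}. The twisted solution satisfies $q=-a_1/x+O(x^{-2})$.

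The poles of a solution of $P_{IV}$ are simple with residue $\pm1$. So if $a_1\notin\ZZ$, our solution is not rational, hence not algebraic.

If $a_1\in\ZZ$, we may assume $a_1=0$ and $\Re a_2>0$. By uniqueness, the twisted solution is then $q=0$, $p=\phi'/\phi$, where
$$\phi=\sum_{k\ge0}c_kx^{-a_2-2k},\qquad \frac{c_{k+1}}{c_k}=-\frac{(a_2+2k)(a_2+2k+1)}{4(k+1)} .$$
The series $\phi$ diverges, so $p$ diverges and is not algebraic. In both cases Theorem~\ref{T3} applies.

\subsection{The Equation $P_V$}

If $D=0$ and $C\neq0$, a theorem of Gromak says that $P_V$ is birationally equivalent to $P_{III}$ of type $D_6$, after a quadratic change of the independent variable (see \cite[\S2.2]{OO}). This case follows from Section 3 and Remark~\ref{Rinv}.

If $D\ne0$, scale $x$ so that $D=-1/2$. Let $xH=q(q-1)p(p+x)+a_2xq-a_3qp-a_1p(q-1)$, so that
\begin{equation}\label{PV}
\begin{aligned}
\theta q&=q(q-1)(2p+x)-a_3q-a_1(q-1),\\
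\theta p&=-(2q-1)p(p+x)-a_2x+(a_1+a_3)p .
\end{aligned}
\end{equation}
Put $a_0=1-a_1-a_2-a_3$. Then $1-1/q$ solves $P_V$ with $(A,B,C)=(a_1^2/2,\,-a_3^2/2,\,a_0-a_2)$. The map
$$\pi:(q,p)\mapsto(-p/x,\ x(q-1))$$
transforms \eqref{PV} into the same system with parameters $(a_2,a_3,a_0)$ in place of $(a_1,a_2,a_3)$.

The substitution $q=\xi$, $p=x\eta$ gives $h=\xi(\xi-1)\eta(\eta+1)$, and $c(h)=-2$. The twisted solution lies in $\CC[[1/x]]^2$, with $q=a_1/x+O(x^{-2})$ and $p=a_2+O(x^{-1})$.

\begin{lemma}
If this solution is algebraic, then $a_1\in\ZZ$ or $a_2\in\ZZ$.
\end{lemma}

\begin{proof}
We may assume $a_1a_2\neq0$. The solution is unramified at infinity, hence rational. Put $f=q(q-1)$ and $g=a_3q+a_1(q-1)$. Eliminating $p$ gives
$$\theta^2q=\frac{2q-1}{2f}\big((\theta q)^2-g^2\big)+(a_1+a_3)g+\frac{x^2}2(2q-1)f+(a_0-a_2)xf .$$
So the poles of $q$ in $\CC^*$ are simple with residue $\pm1$. By the symmetry $\pi$, so are those of $p/x$.

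If $q$ is regular at $0$, the residue theorem gives $a_1\in\ZZ$. If $q$ has a pole at $0$, then $(q-1)(2p+x)=\theta q/q+a_1+a_3-a_1/q$ is regular there. Thus $p(0)=0$, and the residue theorem for $p/x$ gives $a_2\in\ZZ$.
\end{proof}

If $a_1$ or $a_2$ is an integer, then $\pi$ and the translations reduce us to $a_1=0$, $\Re a_2>0$, $\Re a_3>0$. The twisted solution is then $q=0$, $p=-\theta\phi/\phi$, where
$$\phi=\sum_{k\geq0}c_kx^{-a_2-k},\qquad \frac{c_{k+1}}{c_k}=-\frac{(a_2+k)(a_2+a_3+k)}{k+1}.$$
Again it diverges. So Theorem~\ref{T3} applies in every case, and the proof of Theorem~\ref{T5} is complete. \qed

\section{Irreducibility of the Second Painlev\'e Hierarchy}

Define differential polynomials by $\mathcal M_0=y$ and $\mathcal M_{n+1}=\mathcal M_n''-4y\,\partial^{-1}(y\mathcal M_n')$, where the primitive has no constant term. The $n$-th member of the hierarchy, with parameter zero, is the equation $\mathcal M_n=xy$, of order $2n$. It is the Euler--Lagrange equation of a polynomial Lagrangian $\pm(y^{(n)})^2/2+\cdots$, so it preserves a closed $2$-form which is everywhere of rank $2n$ (see \cite{MM} for its Hamiltonian structure). Variational equations of low members were used in \cite{CG} to prove non-integrability.

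\begin{proposition}
For every $n\ge1$, the equation $\mathcal M_n=xy$ has a maximal Malgrange pseudogroup. It is minimal and irreducible.
\end{proposition}

\begin{proof}
Along $y=0$, the first variational equation is $y^{(2n)}=xy$. Its Galois group over $\CC(x)$ is $Sp_{2n}$ by Katz \cite{Ka}. By Theorems~\ref{T2} and~\ref{T4}, it suffices to show that the unipotent kernel of $G_3\to G_1$ is nontrivial. It is enough to do so over the larger field $K=\CC((x^{-1/4n}))$.

The polynomial $\mathcal M_n$ is odd in $y$. Its cubic part satisfies $C_0=0$ and
$$C_{n+1}=C_n''-2y\sum_{j=0}^{2n}(-1)^jy^{(j)}y^{(2n-j)} .$$
For $y=u_1e^{kx}+u_2e^{-kx}$, write the coefficient of $u_1^2u_2e^{kx}$ in $C_n$ as $c_nk^{2n-2}$. The recursion gives $c_{n+1}=c_n-(8n+6)$, so $c_n=-2n(2n+1)$.

The field $E_1$ is generated over $K$ by exponentials. It contains the solutions
$$\phi_\pm=x^{-(2n-1)/4n}\exp\Big(\pm\tfrac{2n}{2n+1}x^{1+1/2n}\Big)(1+\cdots).$$
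Expand the nearby solutions with linear part $u_1\phi_++u_2\phi_-$, and let $\psi\in E_3$ be the coefficient of $u_1^2u_2$. Then
$$\phi_-\,(\psi^{(2n)}-x\psi)=-c_n\,x^{1-1/n}\phi_+^2\phi_-^2\,(1+\cdots)=-\frac{c_n}x\,(1+\cdots)\in K .$$
The left side equals $\phi_-\psi^{(2n)}-\phi_-^{(2n)}\psi$, which is a derivative in $E_3$. Hence $\log x\in E_3$. By the Kolchin--Ostrowski theorem, $\log x\notin E_1$.
\end{proof}

We do not settle the case of an arbitrary parameter when $n\ge2$.

\appendix
\bigskip
\centerline{\textbf{\Large Appendix}}

\section{Review on Transversal Coframes}

\subsection{The Principal Connection}

Let $T_k\to M^\circ$ be the bundle whose fibre at a point consists of the $k$-jets of $N$-tuples of independent formal first integrals vanishing there. It is an algebraic principal $\Gamma_k$-bundle, and $T_0=M^\circ$. Continuation along the leaves lifts $X$ to a $\Gamma_k$-invariant field on $T_k$. Let $I_k\subset\CC(T_k)$ be the field of first integrals of this lift, and put $r_k=\trdeg I_k/\CC$.

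Suppose that $I_0=\CC$, and let $G_k^{gen}$ be the group of the generic solution. The connection becomes trivial over $E_k$, where its first integrals are the functions on $\Gamma_k$. Taking Galois invariants gives
\begin{equation}\label{gen}
I_k\simeq\CC(\Gamma_k)^{G_k^{gen}},\qquad r_k=\codim G_k^{gen}.
\end{equation}

\subsection{Invariant Forms}

Let $\fs$ be $\Sv$ or $\Hv$, and let $\gamma_0$ be the corresponding standard volume or symplectic form. Let $\Sigma_k\subset\Gamma_k$ be the stabilizer of the $(k-1)$-jet of $\gamma_0$. Its Lie algebra is $\bigoplus_{1\le m\le k}\fs^{(m)}$.

\begin{lemma}\label{Lforms}
Let $\alpha,\gamma$ be as in Theorem~\ref{T2}. Then $Mal(X)$ is maximal if and only if $r_k\le\codim\Sigma_k$ for all $k\geq1$. In that case $I_0=\CC$ and $G_k^{gen}$ is conjugate to $\Sigma_k$.
\end{lemma}

\begin{proof}
Over a dense open set, the jets $u$ with $u^*\gamma_0=\gamma$ to order $k-1$ form an invariant principal $\Sigma_k$-subbundle $T_k^\gamma\subset T_k$. Adjoin to $u$ the local primitive of $\alpha$ which vanishes at the base point, and invert. This embeds $T_k^\gamma$ in the frame bundle $R_kM$, compatibly with $X$. So $T_k$ and $R_kM$ are obtained from $T^\gamma_k$ by extending the structure group to $\Gamma_k$, and to the analogous group $\Gamma_k'$ in $N+1$ variables.

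The group $\Sigma_k$ is an extension of $SL_N$ or $Sp_N$ by a unipotent group. It is therefore special \cite{Se}, and the quotient maps of $\Gamma_k$ and $\Gamma_k'$ by $\Sigma_k$ have rational sections. This gives birational isomorphisms
$$T_k\sim T_k^\gamma\times(\Gamma_k/\Sigma_k),\qquad R_kM\sim T_k^\gamma\times(\Gamma_k'/\Sigma_k),$$
under which $X$ acts on the first factors only. The first integrals on such a product are generated by those on $T_k^\gamma$ and by the functions on the second factor.

The functions on $\Gamma'_k/\Sigma_k$ are generated by the Taylor coefficients of $\alpha$ and $\gamma$ in a frame. The right side of \eqref{max} acts transitively on their level sets. Thus both conditions of the lemma say that no $T_k^\gamma$ has a nonconstant rational first integral. The last assertion follows from \eqref{gen}, since $\Sigma_k$ is connected.
\end{proof}

\section{The Lie Algebra of a Solution}

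\subsection{Formal Expansion of the Invariants}

Fix a solution $y$, with $E$ and $u$ as in Section 1.2. Choose $\tau$ with $X\tau=1$ and $\tau(y)=0$. The completed local ring of $M_E$ at $y$ is $O=E[[\tau,u]]$, and $X=\partial_\tau$. The jets of $u$ trivialize $T_k$ over $O$. So $\CC(T_k)$ embeds in $\Frac(O\otimes\CC[\Gamma_k])$, where the lift of $X$ is again $\partial_\tau$. A formal field $v$ in the variables $u$ has a natural prolongation $v^{(k)}$ to coframes of order $k$.

Let $\partial$ be any $\CC$-derivation of $E$. It has two continuous extensions to $O\otimes\CC[\Gamma_k]$. The first, $\partial'$, kills the functions of $T_k$. The second, $\partial''$, kills $\tau$, $u$ and $\CC[\Gamma_k]$. Both commute with $X$. So on $O$ their difference is an $E$-linear field $g(u)\partial_\tau+v_\partial$, where
$$v_\partial=-\sum_i\partial'(u_i)\,\frac{\partial}{\partial u_i}$$
has coefficients in $E[[u]]$. The trivialization is natural in the chart $u$, and $\partial'$ moves this chart by $-v_\partial$. Hence, on coframes,
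\begin{equation}\label{diff}
\partial''-\partial'=g(u)\,\partial_\tau+v_\partial^{(k)} .
\end{equation}

\begin{lemma}\label{Lconst}
Every $F\in I_k$ belongs to $\Frac(\CC[[u]]\otimes\CC[\Gamma_k])$.
\end{lemma}

\begin{proof}
We have $v_\delta=0$ and $\delta'F=\partial_\tau F=0$. So $\delta''F=0$ by \eqref{diff}.

Choose a finite-dimensional space $V\subset\CC[\Gamma_k]$ such that the space of pairs $(a,b)\in(O\otimes V)^2$ with $a=Fb$ is nonzero. This space is closed in a countable product of copies of $E$, and it is stable under $\delta''$. Take its topological basis in reduced echelon form. The derivative of a basis vector vanishes at all pivots, so it is zero. Thus $F=a/b$ with $a,b$ having coefficients in $\CC$. Finally, $\partial_\tau F=0$ allows us to replace $a$ and $b$ by their lowest terms in $\tau$.
\end{proof}

We can now define the closed Lie subalgebra
$$\fa=\{v\in\W\mid v^{(k)}F=0\ \text{ for all $k$ and all }F\in I_k\}.$$
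For the generic solution, $\fa$ is the \emph{transversal Lie algebra of $Mal(X)$}.

\begin{proposition}\label{Plow}
We have $\fg\subset\fa$, and the values at $0$ of the fields of $\fa$ form a space of dimension at least $\trdeg\CC(y)/\CC-1$.
\end{proposition}

\begin{proof}
Let $F\in I_k$ and let $\partial$ be a $\CC$-derivation of $E$. Then $\partial'F=0$, and $\partial''F=0$ by Lemma~\ref{Lconst}. So $v_\partial^{(k)}F=0$ by \eqref{diff}. This condition is a system of linear equations over $\CC$, each involving finitely many coefficients of $v_\partial$. Therefore, applying any $\CC$-linear form $E\to\CC$ to the coefficients of $v_\partial$ gives an element of $\fa$.

If $\partial$ runs over the $K$-derivations of $E$ commuting with $\delta$, then $v_\partial$ runs over $\fg$. This proves the inclusion.

For $f$ regular at $y$, the value of $(\partial''-\partial')f$ at $y$ is $\partial(f(y))$. So $v_\partial(0)$ is the tangent vector $\partial y$ modulo $X$. Every derivation of $\CC(y)$ extends to $E$, and the vectors $\partial y$ span an $E$-space of dimension $\trdeg\CC(y)/\CC$.
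\end{proof}

If $X$ has an invariant form $\gamma$ as in Theorem~\ref{T2}, its components in a coframe lie in $I_1$. So $\gamma$ is a form in $u$ with coefficients in $\Frac\CC[[u]]$, and $\fa$ preserves it. If $\gamma$ is regular and nondegenerate at $y$, a change of $u$ with constant coefficients gives $\gamma=\gamma_0$, and then $\fa\subset\fs$.

\subsection{Counting the Invariants}

We consider linear differential operators $P(v)=\sum c_{i,\beta}(u)\,\partial^\beta v_i$ from fields to functions. Say that $\gr\fa$ is \emph{dense in} $\fs$ if every such operator with polynomial coefficients which kills $\gr\fa$ also kills $\fs$.

\begin{lemma}\label{Ldense}
The algebra $\gr\fa$ is dense in $\fs$ in each of the following cases:
\begin{itemize}
\item[(i)] it contains $\fs^{(1)}$ and $\fs^{(m)}$ for some $m\ge2$;
\item[(ii)] $N=2$, and it contains the Hamiltonian fields of monomials $u^\beta$ whose exponents are Zariski dense in $\CC^2$.
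\end{itemize}
\end{lemma}

\begin{proof}
In case (i), $[\fs^{(m)},\fs^{(l)}]$ is a nonzero submodule of the irreducible module $\fs^{(m+l-1)}$. So $\gr\fa$ contains $\fs^{(l)}$ for infinitely many $l$. The exponents $\beta$ with $|\beta|=l+1$, for these $l$, are Zariski dense in $\CC^N$.

The polynomial fields of $\fs$ are spanned by the fields $L(u^\beta)$. Here $L$ is the symplectic gradient if $\fs=\Hv$, and is one of the maps $f\mapsto(\partial_jf)\partial_i-(\partial_if)\partial_j$ if $\fs=\Sv$. If $P$ has polynomial coefficients, then $PL(u^\beta)=\sum_ep_e(\beta)u^{\beta+e}$, a finite sum in which the $p_e$ are polynomials. In both cases the $p_e$ vanish on a Zariski dense set, so $PL=0$.
\end{proof}

\begin{proposition}\label{Pcount}
If $\gr\fa$ is dense in $\fs$, then $r_k\le\codim\Sigma_k$ for all $k\geq1$. If moreover $\fs=\Sv$, no nonconstant element of $I_1$ is invariant under the homotheties of $\Gamma_1=GL_N$.
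\end{proposition}

\begin{proof}
Take $F_1,\dots,F_r\in I_k$ algebraically independent, with $r=r_k$. Their differentials are independent. At each coframe, the map $j_kv\mapsto v^{(k)}$ identifies $k$-jets of fields with tangent vectors. So the maps $v\mapsto v^{(k)}F_j$ are independent operators of order at most $k$. Specialize the variable in $\Gamma_k$ to a general complex point and clear denominators. We get operators $P_1,\dots,P_r$ with coefficients in $\CC[[u]]$, linearly independent over this ring, which kill $\fa$.

Give $u^a\partial^\beta$ the weight $|a|-|\beta|$, and let $\ini(P)$ be the part of lowest weight of $P$. Then $\ini(P_j)$ has polynomial coefficients and kills $\gr\fa$.

Ziglin's argument \cite{Zi} makes these initial forms independent. The lowest weight of $P_1\wedge\dots\wedge P_r$ exceeds the sum of the lowest weights of the $P_j$ by an integer $d\geq0$, and $d=0$ exactly when the $\ini(P_j)$ are independent over $\CC[u]$. Suppose that $\sum f_j\ini(P_j)=0$ is a homogeneous relation with, say, $f_1\ne0$. Replacing $P_1$ by $\sum f_jP_j$ lowers $d$. So we may assume $d=0$.

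By density, the $\ini(P_j)$ kill the polynomial fields of $\fs$. At a general point of $\CC^N$ they are $r$ independent linear forms on $k$-jets of fields. The polynomial fields of $\fs$ are stable under translations, so their $k$-jets at that point form a subspace of codimension $\codim\Sigma_k$. This proves the inequality.

Now let $F\in I_1$ be nonconstant and invariant under homotheties. It gives an operator $P\neq0$ of order at most one whose matrix of first order coefficients has trace zero. The same is true of $\ini(P)$. But an operator of order at most one which kills $\Sv$ equals $f\cdot\dv$, with trace $Nf$. So $\ini(P)=0$, a contradiction.
\end{proof}

\section{The Proofs}

\subsection{Proof of Theorem \ref{T1}}

Assume (a). Then $\gr\fg$ contains $\mathfrak{sl}_N$, and for some $m\ge2$ its part of degree $m$ is a submodule not contained in $\Rv^{(m)}$. So it contains $\Sv^{(m)}$. By Proposition~\ref{Plow} and Lemma~\ref{Ldense}, $\gr\fa$ is dense in $\Sv$. Under (c), the same density holds for the generic solution.

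We show that this density, at any solution, implies (b). Functions on $M$ are invariant under homotheties, so $I_0=\CC$ by Proposition~\ref{Pcount}. By the same proposition and \eqref{gen}, $G_1^{gen}$ maps onto $PGL_N$, so it contains $SL_N$.

Next, $r_2\le\codim\Sigma_2=N+1$. So the kernel of $G_2^{gen}\to G_1^{gen}$ has codimension at most $N+1$ in $\W^{(2)}$. Since
$$\dim\Sv^{(2)}=\tfrac12N^2(N+1)-N>N+1,$$
this kernel contains a nonzero element of $\Sv^{(2)}$, which is not radial. This is (b).

Clearly (b) implies (a). Finally assume (b), and consider the generic solution. Then $\gr\fg$ contains $\Sv^{(1)}$ and $\Sv^{(2)}$, hence every $\Sv^{(m)}$ with $m\geq1$. By Proposition~\ref{Plow}, $\fa$ is transitive and infinite-dimensional, and its linear isotropy contains $\mathfrak{sl}_N$. By Cartan's classification \cite{Ca,SS}, a closed subalgebra of $\W$ with these three properties is conjugate to one of the three algebras in (c). This is our only use of that classification. \qed

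\subsection{Proof of Theorem \ref{T2}}

If $Mal(X)$ is maximal, Lemma~\ref{Lforms} shows that the generic solution has $G_1=\Sigma$ and $\dim G_2>\dim\Sigma$.

Conversely, take a solution as in the statement. We claim that $\gr\fg\subset\fs$. In the symplectic case this was seen in B.1.

In the volume case, write $\gamma=f\,du_1\wedge\dots\wedge du_N$ with $0\neq f\in\Frac\CC[[u]]$. Let $f_0$ be the initial form of $f$, a homogeneous rational function. For $v\in\fg$ we have $v(f)+f\dv v=0$. So $v_0=\ini(v)$ satisfies
$$v_0(f_0)+f_0\dv v_0=0 .$$
Taking $v_0\in\mathfrak{sl}_N$ shows that $f_0$ is $SL_N$-invariant, hence constant. Then $\dv v_0=0$ for every $v$, which proves the claim.

Thus $\gr\fg$ equals $\fs^{(1)}$ in degree one. Since $\dim G_k>\dim\Sigma$, it is nonzero in some degree $m\ge2$, and it contains $\fs^{(m)}$ by irreducibility. We conclude by Proposition~\ref{Plow}, Lemma~\ref{Ldense}, Proposition~\ref{Pcount} and Lemma~\ref{Lforms}. \qed

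\subsection{Proof of Theorem \ref{T3}}

Choose $u$ so that $\gamma=du_1\wedge du_2$, and identify the fields of $\fa$ with their Hamiltonians modulo constants. Put $\nu=u_1u_2$. Since $y$ is twisted, we may assume that $\gr\fa$ contains $\nu$ and $\nu^2$. The monomials of a given degree have distinct weights under $\{\nu,\cdot\}$. So $\gr\fa$ is spanned by monomials.

Suppose that one of them is not a power of $\nu$, say $u_1^d\nu^j$ with $d>0$. We have
$$\{u_1^d\nu^j,\,u_1^e\nu^l\}=(dl-ej)\,u_1^{d+e}\nu^{j+l-1}.$$
Bracketing with $\nu^2$ gives $u_1^d\nu^l\in\gr\fa$ for all $l\ge j$. By induction, for each $i\ge1$ we get $u_1^{id}\nu^l\in\gr\fa$ for all large $l$. The exponents $(id+l,l)$ are Zariski dense. By Lemma~\ref{Ldense}(ii), Proposition~\ref{Pcount} and Lemma~\ref{Lforms}, $Mal(X)$ is maximal.

So if $Mal(X)$ is not maximal, $\gr\fa$ is spanned by powers of $\nu$. In particular all fields of $\fa$ vanish at $0$, and $y$ is algebraic by Proposition~\ref{Plow}.

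Take $h=\nu+\cdots$ in $\fa$. After a formal symplectic change tangent to the identity, $h$ is a series in $\nu$. For $f\in\fa$, the bracket $\{h,f\}=h'(\nu)\{\nu,f\}$ lies in $\fa$. If it were nonzero, its initial form would lie in the image of $\{\nu,\cdot\}$, and so would not be a multiple of a power of $\nu$. Hence $f\in\CC[[\nu]]$, and $\fa$ is abelian. By Proposition~\ref{Plow}, applied over $\CC(y)$ with the same $u$, all the Galois groups over $\CC(y)$ have abelian Lie algebras. \qed

\subsection{Proof of Theorem \ref{T4}}

By C.1 or Lemma~\ref{Lforms}, $I_0=\CC$, and the graded Lie algebra of $G_k^{gen}$ contains $\fs^{(m)}$ for $1\le m\le k$.

\emph{Minimality.} Let $y$ be generic over $\CC(x)$, and suppose that $e=\trdeg L(y)/L$ satisfies $0<e<N$. Let $U\subset M^\circ$ be an affine open set on which $x$ is regular. Let $J\subset L\otimes\CC[U]$ be the ideal of $y$ over $L$. It is stable under $\delta'+X$, and it defines a subvariety $Z$ of dimension $e$ in a fibre of $x$.

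The field of definition $L_0$ of $J$ is finitely generated over $\CC$. It is generated by the coefficients of the reduced echelon basis of $J$, taken with respect to a $\CC$-basis of $\CC[U]$. For $f$ in this basis, $\delta'f$ has no pivot terms and $\delta'f+Xf\in J$. So $-\delta'f$ is the remainder of $Xf$, and has coefficients in $L_0$. Thus $L_0$ is a differential field, and we may assume $L=L_0$.

Now $L(y)$ has finite transcendence degree $t$ over $\CC(y)\simeq\CC(M)$. Adjoin the algebraic closure $C'$ of its constants, and call the resulting field $K$. Extension of constants does not change Galois groups. So the group $G_k'$ of the $k$-th variational equation over $K$ has codimension at most $t$ in $G_k^{gen}\otimes C'$, for every $k$.

The variety $Z$ is smooth at its generic point $y$. The formal first integrals vanishing on $Z$ form a $\delta'$-stable ideal. So in the coordinates $u$, the groups $G_k'$ preserve the jets of a smooth formal subvariety of dimension $e$. The initial forms of $\mathrm{Lie}(G_k')$ are therefore tangent to its tangent space $V$.

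Choose a linear form $\ell$ which is nonzero on $V$, and a vector $w\notin V$ with $\ell(w)=0$. In the symplectic case, take $\ell$ general and $w$ its symplectic gradient. For every $m\geq1$, the field $\ell^mw\in\fs^{(m)}$ is not tangent to $V$. So $G_k'$ has codimension at least $k$, which is impossible for $k>t$.

\emph{Irreducibility.} Suppose that $y$ is generic over $\CC(x)$ and lies in a tower as in Section 1.1. By minimality there is an $i$ such that $y$ is generic over $K_i$ and algebraic over $K_{i+1}$. This step has transcendence degree at least $N$, so $K_{i+1}=K_i(f)$ is a linear or an abelian step.

Adjoin a solution $\tilde f$ of the same equation which is a generic point, over $K_{i+1}(y)$, of the general linear group or of the abelian variety. Then $c=\tilde f^{-1}f$, or $c=f-\tilde f$, is constant. The solution $y$ is generic over $K_i(\tilde f)$ and algebraic over $K_i(\tilde f,c)$. Adjoin the coordinates of $c$ one at a time. The transcendence degree of $y$ drops by at most one at each step, so it takes the value $N-1$. Since $N\geq2$, this contradicts minimality. \qed

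\end{document}
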